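# Canonical Fano threefolds of degree greater than 64

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are exactly six Fano threefolds with canonical singularities and anticanonical degree greater than 64. No assumption is made on the Gorenstein index, the Picard number or $\mathbb Q$-factoriality. In particular, every non-Gorenstein canonical Fano threefold has degree at most $200/3$, with equality only for $\mathbb P(1,1,3,5)$. We also show that every terminal Fano threefold has degree at most 64, with equality only for $\mathbb P^3$.

## 1. Introduction

We work over $\mathbb C$. A normal projective threefold $X$ is *Fano* if $-K_X$ is ample, and *weak Fano* if $-K_X$ is nef and big. Its *degree* is $(-K_X)^3$. To our knowledge, the best previous results on large degrees are the following.

- **Gorenstein canonical case.** Prokhorov [P05] proved that the degree is at most 72, with equality only for $\mathbb P(1,1,1,3)$ and $\mathbb P(1,1,4,6)$. Karzhemanov [K] classified those of degree greater than 64; the other degrees are 70 and 66.
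- **$\mathbb Q$-factorial case with Picard number one.** For terminal singularities the degree is at most 64 [N, P07]. For canonical singularities, Jiang, Liu and Liu [JLL] proved the bound 72. Li [Li] improved it to $200/3$ when $X$ is not Gorenstein, and showed that equality forces the Fano index to be 2, 4 or 10.
- **General canonical case.** Jiang, Zhang and Zou [JZZ] proved the bound 72 and characterized equality. They also showed that, in degree greater than 64, a terminalization has a birational contraction onto a $\mathbb Q$-factorial canonical Fano threefold of Picard number one.

The target of that contraction can be Gorenstein when the source is not. So [JZZ] and [Li] together do not extend Li's bound to higher Picard number.

We give the complete classification above 64. Besides weighted projective spaces, three threefolds occur (see §2.3).

- $X_{70}$ is the anticanonical model of the blow-up of $\mathbb P(1,1,4,6)$ at a general point of its singular curve.
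- $X_{133/2}$ is the weighted blow-up of the $\frac13(1,1,2)$ point of $\mathbb P(1,1,3,5)$ with weights $\frac13(1,1,2)$.
- $X_{66}$ is the anticanonical model of the blow-up of the $\frac12(1,1,1)$ point of $X_{133/2}$.

**Theorem 1.1.** *Up to isomorphism, the canonical Fano threefolds of degree greater than 64 are exactly the following.*

| Threefold | Degree | Gorenstein index |
|---|---|---|
| $\mathbb P(1,1,1,3)$ | $72$ | 1 |
| $\mathbb P(1,1,4,6)$ | $72$ | 1 |
| $X_{70}$ | $70$ | 1 |
| $\mathbb P(1,1,3,5)$ | $200/3$ | 3 |
| $X_{133/2}$ | $133/2$ | 2 |
| $X_{66}$ | $66$ | 1 |

**Corollary 1.2.** *Let $X$ be a non-Gorenstein canonical weak Fano threefold. Then $(-K_X)^3\le 200/3$, with equality if and only if its anticanonical model is $\mathbb P(1,1,3,5)$. If the inequality is strict, then either the anticanonical model is $X_{133/2}$ or $(-K_X)^3\le64$.*

**Theorem 1.3.** *A terminal Fano threefold has degree at most 64, with equality only for $\mathbb P^3$.*

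The Gorenstein part of Theorem 1.1 is due to Prokhorov and Karzhemanov. The non-Gorenstein part is new. Corollary 1.2 removes both the Picard number and the $\mathbb Q$-factoriality hypotheses from Li's theorem. It also identifies the equality case, so Li's indices 2 and 4 do not occur, and it determines all degrees down to 64. Theorem 1.3 is new outside the Gorenstein case and the $\mathbb Q$-factorial case of Picard number one.

**Method.** In §§3–4 we show that, in degree greater than 64, a terminalization contracts birationally onto $\mathbb P(1,1,n,n+2)$ with $n\in\{1,3,4\}$. In §5 we classify the threefolds with such a contraction.

Several techniques are borrowed. The estimate of the volume by restriction to a ruled surface follows [JZ, JZZ], and the estimate for two pencils follows [Lai, JZZ]. The use of the connectedness theorem on a del Pezzo fibration comes from [J, JZ]. Degeneration to monomial ideals is used as in [dFEM].

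## 2. Preliminaries

### 2.1. Quoted results

We use standard facts from [KM] and [Laz], including inversion of adjunction, the Kollár–Shokurov connectedness theorem and Nadel vanishing. A $\mathbb Q$-factorial variety of Fano type is a Mori dream space [BCHM, HK]. Being of Fano type is preserved by birational contractions and by surjective morphisms with connected fibres [PS, Lemma 2.8]. We also use three more specific results.

**(A)** *A $\mathbb Q$-factorial terminal Fano threefold of Picard number one has degree at most 64, with equality only for $\mathbb P^3$.*

In the non-Gorenstein case the degree is at most $125/2$ [P07]. In the Gorenstein case there is a smoothing [N], which preserves the degree and the Fano index [JR]. The claim then follows from the smooth classification and the fact that index 4 characterizes $\mathbb P^3$.

**(B)** [HJL, Theorem 1.4] *Let $Y\to Z$ be a projective surjection of normal varieties with connected fibres and relative dimension one. If $Y$ is canonical, $-K_Y$ is ample over $Z$, and $K_Z$ is $\mathbb Q$-Cartier, then $Z$ is $\frac12$-lc.*

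**(C)** [JLL, Theorems 3.8 and 4.6], [R, (10.3)] *Let $T$ be a $\mathbb Q$-factorial canonical Fano threefold of Picard number one. Let $q$ be the largest integer such that $-K_T\sim_{\mathbb Q}qA$ for a Weil divisor $A$. If $q\ge6$, then*
$$\frac{q^2+2q-4}{4q^2}(-K_T)^3\le c_2(T)\cdot c_1(T)=24-\sum_i\Big(r_i-\frac1{r_i}\Big),$$
*where the $r_i$ are the indices in Reid's basket of $T$.*

The index of every non-Gorenstein point on a terminalization of $T$ occurs among the $r_i$.

### 2.2. Models and contractions

A *model* is a $\mathbb Q$-factorial terminal weak Fano threefold $X$. Write
$$V(X)=(-K_X)^3,\qquad R_m(X)=H^0(X,-mK_X),\qquad \bar X=\operatorname{Proj}\bigoplus_m R_m(X).$$
Every canonical Fano threefold is $\bar X$ for some model $X$. The integer $m$ is always sufficiently divisible. Fix such an integer $m_0$, and let $\mathcal M=\frac1{m_0}|-m_0K_X|$, which is base point free. Orders and multiplicities of a linear system are those of a general member.

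A *contraction of $X$* is a normal projective threefold $Y$ with $K_Y$ $\mathbb Q$-Cartier, together with a birational map $X\dashrightarrow Y$ whose inverse contracts no divisor. Let $\mathcal M_Y$ be the strict transform of $\mathcal M$; it has no fixed component. Discrepancies are denoted by $a(E,\cdot)$. A prime divisor $E$ on $X$ is *essential over $Y$* if $a(E,Y)>0$.

**Lemma 2.1.** *Let $Y$ be a contraction of a model $X$.*

1. *For every divisor $E$ over $Y$, we have $a(E,Y,\mathcal M_Y)=a(E,X)\ge0$. Equality holds exactly when $E$ is a divisor on $X$. In particular, $Y$ is canonical.*
2. *$R_m(X)=\{s\in R_m(Y):\operatorname{ord}_E s\ge m\,a(E,Y)\text{ for all essential }E\}$.*
3. *$Y$ is of Fano type, and every $\mathbb Q$-factorial terminalization of $Y$ is a contraction of $X$.*

*Proof.* Since $K_X+\mathcal M\sim_{\mathbb Q}0$, the pairs $(X,\mathcal M)$ and $(Y,\mathcal M_Y)$ are crepant birational. This gives (1), because $X$ is terminal and $\mathcal M$ is free.

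A section $s\in R_m(Y)$, viewed as a rational section on $X$, has order $\operatorname{ord}_Es-m\,a(E,Y)$ along $E$. This gives (2).

By (1), every divisor with $a(E,Y)=0$ lies on $X$. Together with §2.1, this gives (3). ∎

**Lemma 2.2.** *Let $\mathcal N$ be a positive rational multiple of a linear system without fixed components on a smooth variety $U$.*

1. *Suppose $\dim U=2$ and $\operatorname{mult}_p\mathcal N\le1$. Then every divisorial valuation $v$ centred at $p$ satisfies $A(v)-v(\mathcal N)\ge v(\mathfrak m_p)$, where $A$ is the log discrepancy on $U$.*
2. *Suppose $\dim U=3$ and $E$ is exceptional with $a(E,U,\mathcal N)\le0$. The multiplicity of $\mathcal N$ along the centre of $E$ is $\ge1$ if the centre is a curve, and $>1$ if it is a point.*

*Proof.* Suppose $\operatorname{mult}_p\mathcal N\le1$, and take $\dim U-1$ general smooth hypersurfaces $H_i$ through $p$. By inversion of adjunction, $(U,\mathcal N+\sum H_i)$ is lc at $p$. This proves (1) and the point case of (2). For the curve case, rescale $\mathcal N$ to have multiplicity one along the curve and apply (1) on a general transversal surface. ∎

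### 2.3. The examples

For $n\in\{1,3,4\}$, let $P_n=\mathbb P(1,1,n,n+2)$, with coordinates $x_0,x_1,z,w$. It is canonical by the Reid–Tai criterion. We have $-K_{P_n}=\mathcal O(2n+4)$, so the degrees are $72$, $200/3$ and $72$. Put
$$\Lambda=\{x_0=x_1=0\},\qquad p_z=(0:0:1:0),\qquad p_w=(0:0:0:1).$$
The point $p_w$ is the centre of a crepant divisor, with weights $\frac1{n+2}(1,1,n)$. For $n=4$ so is $p_z$, with weights $\frac14(1,1,2)$.

**The threefold $X_{70}$.** The points of $\Lambda\setminus\{p_z,p_w\}\subset P_4$ form one torus orbit. Near $p=(0:0:1:1)$, the variety $P_4$ is $(\mathbb C^2/\pm1)\times\mathbb C$, with coordinates $x_0,x_1$ and $u=w^2-z^3$.

The blow-up of $\mathfrak m_p$ is Gorenstein and canonical. Its exceptional divisor $Q_1$ is a quadric cone of discrepancy 1. The sections of $\mathcal O(12)$ vanishing at $p$ generate $\mathfrak m_p\otimes\mathcal O(12)$. So the blow-up is weak Fano, of degree $72-2=70$.

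**The threefolds $X_{133/2}$ and $X_{66}$.** Let $W_2\to W_1\to P_3$ be the two blow-ups described in §1. Their exceptional divisors $E_1,E_2$ have weights $\frac13(1,1,2)$ and $\frac13(2,2,1)$ in $(x_0,x_1,w)$. Their discrepancies over $P_3$ are $\frac13$ and $\frac23$.

The anticanonical polytope of $P_3$ has vertices $x_0^{10},x_1^{10},z^{10/3},w^2$. The first blow-up cuts off $z^{10/3}$ at $x_0z^3$, $x_1z^3$ and $z^{5/2}w^{1/2}$. These points are interior to the three edges. So $W_1=X_{133/2}$ is Fano, of degree $\frac{200}3-\frac16=\frac{133}2$. Its singular points are $\frac12(1,1,1)$ and the Gorenstein point $\frac15(1,1,3)$.

The second blow-up cuts off $z^{5/2}w^{1/2}$ at $x_0z^3$, $x_1z^3$ and $w^2$, the other ends of its three edges. So $W_2$ is a Gorenstein canonical weak Fano threefold of degree $\frac{133}2-\frac12=66$. The divisor $-K_{W_2}$ has degree zero on the strict transform of $\Lambda$.

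None of the six threefolds in Theorem 1.1 is terminal, because the crepant divisor over $p_w$ remains crepant and exceptional.

## 3. Fibrations over a surface

A *fibration* is a surjective morphism with connected fibres between normal projective varieties.

**Proposition 3.1.** *Let $X$ be a model with $V=V(X)\ge64$. Suppose that some $\mathbb Q$-factorial contraction of $X$ has a fibration over a surface. Then either one of $P_1,P_3,P_4$ is a contraction of $X$, or $V=64$ and $\bar X$ is not terminal.*

*Proof.* Take a terminalization and run a $K$-MMP over the surface. We obtain a terminal contraction $Y$ of $X$ and a Mori fibre space $Y\to Z_0$ with $\dim Z_0=2$.

The surface $Z_0$ is of Fano type, so it has a birational morphism to its anticanonical model $Z$. Let $\pi:Y\to Z$ be the composite, and put $d=K_Z^2$. Outside a finite subset of $Z$, both $Y$ and $Z$ are smooth, $Z_0\cong Z$, and $\pi$ is flat. Call this open set $Z^\circ$.

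**Step 1. If $d>8$, then $Z\cong\mathbb P(1,1,n)$ with $n\in\{1,3,4\}$. In particular, $d\le9$.**

The relative anticanonical model of $Y$ over $Z$ is a contraction of $X$, so it is canonical. By (B), $Z$ is $\frac12$-lc. An exceptional $(-k)$-curve on the minimal resolution $\tilde Z$ has log discrepancy at most $2/k$. Hence the rational surface $\tilde Z$ has no curve of self-intersection less than $-4$. Also $\operatorname{vol}(-K_{\tilde Z})=d$.

Suppose $\rho(\tilde Z)\ge3$. Then $\tilde Z$ dominates the blow-up $T$ of $\mathbb F_k$ at a point off the negative section $\sigma$, for some $1\le k\le4$. If $k\le3$, then $T$ dominates $\mathbb F_{k-1}$, so $d\le8$. If $k=4$, the positive part of $-K_T$ is $-K_T-\frac12\sigma$, whose square is 8. Again $d\le8$.

So $d>8$ forces $\tilde Z$ to be $\mathbb P^2$, $\mathbb F_3$ or $\mathbb F_4$.

**Step 2. A volume estimate.**

Let $C\subset Z^\circ$ be a general very ample curve proportional to $-K_Z$. Put $\kappa=-K_Z\cdot C$, so that $\kappa^2/C^2=d$. The surface $S=\pi^{-1}(C)$ is smooth. With $f$ the class of a fibre,
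$$-K_Y|_S\equiv-K_{S/C}+\kappa f,\qquad S|_S\equiv (C^2)f.$$
The first class is nef, because $S$ contains no base curve of $\mathcal M_Y$.

Contract $S$ to a $\mathbb P^1$-bundle $S'\to C$. If $S'$ has a negative section $\sigma$, put $e=-\sigma^2$; otherwise put $e=0$. The push-forward $-K_{S'/C}+\kappa f$ is nef, so $e\le\kappa$.

When $e>0$ we have $-K_{S'/C}\equiv2\sigma+ef$. When $e=0$, the class $-K_{S'/C}$ is nef with square zero. In both cases Zariski decomposition gives
$$\phi(y):=\operatorname{vol}(-K_{S'/C}+yf)=\begin{cases}4y,&y\ge e,\\ (y+e)^2/e,&-e<y<e,\\0,&y\le-e.\end{cases}$$

Let $t_0$ be the largest $t$ for which $-K_Y+t\pi^*K_Z$ is pseudo-effective. The volume of $-K_Y$ is at most $3\int\operatorname{vol}\big((-K_Y-tS)|_S\big)\,dt$, where the integral is over those $t\ge0$ with $-K_Y-tS$ big (see [JZZ, §2.2]). Therefore
$$V\le\frac3{C^2}\int_{(1-t_0)\kappa}^{\kappa}\phi(y)\,dy\le\frac{6\kappa^2+2e^2}{C^2}\le8d.\tag{3.1}$$
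If $t_0\le1$, the first inequality gives $V\le(6\kappa^2+e^2)/C^2\le7d\le63$. Hence $t_0>1$.

**Step 3. A section of $\pi$.**

Fix an effective divisor $D\sim_{\mathbb Q}-K_Y+t\pi^*K_Z$ with $t>1$. Now choose $C$ general with respect to $D$ as well. The push-forward of $D|_S$ to $S'$ is effective of class $-K_{S'/C}+yf$ with $y<0$. So $e>0$. Intersecting with $\sigma$ shows that $\sigma$ has coefficient at least $1-y/e>1$ in this divisor.

By Bertini's theorem, $D$ therefore has a component $B$ of coefficient greater than 1 that contains the strict transform of $\sigma$ and dominates $Z$. Since $D\cdot f=2$, we get $B\cdot f=1$.

As $\rho(Y/Z_0)=1$, the divisor $B$ is ample over $Z_0$. So every fibre over $Z^\circ$ is integral of arithmetic genus zero. Thus
$$\pi^{-1}(Z^\circ)=\mathbb P(\mathcal E),\qquad \mathcal E=\pi_*\mathcal O(B)|_{Z^\circ}.$$
In particular, $S=S'$ and $\sigma=B\cap S$.

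Suppose $d\le8$. Then (3.1) forces $V=64$ and $e=\kappa$, so $-K_Y\cdot\sigma=0$. The curves $\sigma$ sweep out $B$, and a general one is not a base curve of $\mathcal M_Y$. So $X\to\bar X$ contracts $B$, and $\bar X$ is not terminal.

We may therefore assume that $Z=\mathbb P(1,1,n)$, with coordinates $x_0,x_1,z$. Write $\det\mathcal E=\mathcal O(-b)$. Then $e/\kappa=b/(n+2)$, and (3.1) gives
$$64\le\frac{6(n+2)^2+2b^2}{n},\qquad 0<b\le n+2.$$
Hence
$$(n,b)\in\{(1,3),(3,5),(4,5),(4,6)\}.\tag{3.2}$$

**Step 4. The bundle splits.**

Extend $\mathcal E$ reflexively to a vector bundle on the smooth surface $U=\{(x_0,x_1)\ne0\}\subset Z$. The section defining $B$ gives an exact sequence
$$0\to\mathcal O\to\mathcal E\to I_\Gamma(-b)\to0,$$
with $\Gamma\subset U$ finite. We have
$$R_m(X)\subset H^0\big(U,\operatorname{Sym}^{2m}\mathcal E\otimes\mathcal O(m(n+b+2))\big).$$

Choose $s\in R_m(X)$ that does not vanish identically on $B$. Its restriction to $B$ is a nonzero section of $I_\Gamma^{2m}(m(n+2-b))$. By (3.2), this is a weighted form of degree at most $m$. Its multiplicity at any point of $U$ is at most $m$. So $\Gamma=\emptyset$.

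Thus $\mathbb P(\mathcal E)\setminus B$ is a torsor under $\mathcal O_U(b)$. On each affine chart $x_i\ne0$, choose a fibre coordinate $w_i$ of degree $b$, with $w_1=w_0+\gamma$. After changing the $w_i$, we may assume that $\gamma$ involves only monomials $x_0^{-i}x_1^{-j}z^k$ with $i,j\ge1$.

Suppose $\gamma\ne0$, and let $\gamma_k(x)z^k$ be its top term in $z$. Put $N=nk-b\ge2$. Then $\gamma_k$ is a nonzero class in $H^1(\mathbb P^1,\mathcal O(-N))$. It defines a nonsplit extension
$$0\to\mathcal O\to\mathcal G\to\mathcal O(N)\to0$$
on $\mathbb P^1$. Both summands of $\mathcal G$ have degree at most $N-1$.

In each chart, $s$ is a polynomial in $z,w_i$ of degree exactly $2m$ in $w_i$. Give the $x_j$, $z$ and $w_i$ the auxiliary weights $0$, $1$ and $k$. The top weight $\nu$ of $s$ is the same in both charts, and $\nu\ge2mk$.

Divide the top-weight parts by $z^\nu$. We obtain polynomials of degree at most $2m$ in $w_i/z^k$, and they glue under $w_1/z^k=w_0/z^k+\gamma_k$. So they define a nonzero section of
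$$\operatorname{Sym}^{2m}\mathcal G\otimes\mathcal O_{\mathbb P^1}\big(m(n+b+2)-n\nu\big).$$
Every summand of this bundle has degree at most
$$2m(N-1)+m(n+b+2)-2mnk=m(n-b)<0.$$
This is a contradiction, so $\gamma=0$.

Hence $\mathbb P(\mathcal E)\setminus B$ is the total space of $\mathcal O_U(b)$, which is $\mathbb P(1,1,n,b)\setminus\{x_0=x_1=0\}$. After removing finitely many curves, it is an open subset of $Y$. So $\mathbb P(1,1,n,b)$ is a contraction of $X$, and it is canonical by Lemma 2.1. This excludes $\mathbb P(1,1,4,5)$, which has a $\frac14(1,1,1)$ point. ∎

## 4. Del Pezzo fibrations

Call a model $X$ *primitive* if every model that is a contraction of $X$ has the same Picard number as $X$. Every model has a primitive model among its contractions.

Let $X$ be primitive and let $Y$ be a contraction of $X$. A terminalization of the anticanonical model of $Y$ is a model and a contraction of $X$. It is therefore isomorphic to $X$ in codimension one. Hence **the anticanonical model of $Y$ is $\bar X$**.

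**Proposition 4.1.** *Let $X$ be a primitive model with $V=V(X)\ge64$. Then either $\bar X\cong\mathbb P^3$, or some $\mathbb Q$-factorial contraction of $X$ has a fibration over a surface.*

*Proof.* Run a $K$-MMP to obtain a terminal Mori fibre space $Y$. If its base is a point, apply (A). If its base is a surface, we are done. So assume that $Y\to\mathbb P^1$ has $\rho(Y)=2$. All its fibres are irreducible, and a general fibre $F$ is a smooth del Pezzo surface.

Put $\mathcal N=\mathcal M_Y|_F$. Its base points lie on horizontal base curves of $\mathcal M_Y$. For such a curve $\Gamma$, let $E_\Gamma$ be the divisor obtained by blowing up its generic point. Lemma 2.1 gives
$$\operatorname{mult}_p\mathcal N=\operatorname{mult}_\Gamma\mathcal M_Y=1-a(E_\Gamma,X)\le1\qquad(p\in\Gamma\cap F).\tag{4.1}$$

Let $\bar F$ be the image of $F$ in $\bar X$. Computing on a common resolution, with $N_1,N_2\in\mathcal N$ general, we get
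$$\delta:=K_{\bar X}^2\cdot\bar F=K_F^2-\sum_{p\in\operatorname{Bs}\mathcal N}(N_1\cdot N_2)_p\le9.\tag{4.2}$$

The class of $F$ spans one edge of the movable cone of $Y$. The other edge defines an elementary contraction $Y'\to T$ on a small $\mathbb Q$-factorial modification $Y'$ of $Y$. It is divisorial or of fibre type. If $\dim T=2$, we are done.

**Step 1. $T$ is not a curve.**

Suppose it is. Its general fibre $F'$ is a del Pezzo surface with Du Val singularities, since $Y'$ is canonical. Write $-K_Y\sim_{\mathbb Q}\tau F+\tau'F'$ with $\tau,\tau'>0$. Restricting to $F$, whose Fano index is at most 3, gives $\tau'\le3$.

On the minimal resolution of $F'$, the anticanonical class is $\tau$ times a nonzero mobile integral divisor, plus an effective divisor. This resolution maps birationally onto a plane or a quadric. Intersecting with the pull-back of the hyperplane class gives $\tau\le4$.

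The bound (4.2) also holds for $F'$. Pushing forward to $\bar X$, we get $V\le9(\tau+\tau')\le63$, a contradiction.

So $Y'\to T$ contracts a prime divisor $B$, and $T$ is a $\mathbb Q$-factorial Fano threefold of Picard number one. By primitivity, $T=\bar X$. Write
$$-K_Y\sim_{\mathbb Q}\tau F+\beta B,\qquad\tau,\beta>0.$$
Then $-K_T\sim_{\mathbb Q}\tau\bar F$, and hence
$$V=\tau\delta,\qquad\tau\ge64/9>7.\tag{4.3}$$
The curve $B_F=B|_F$ is reduced, and $D:=\beta B_F\equiv-K_F$. In particular, $\beta\le3$.

**Step 2. A non-klt point on $F$.**

Choose distinct fibres $F_1,F_2$, taking $F_1$ multiple if a multiple fibre exists. If all fibres are reduced, set $g=2$ and $\Theta=F_1+F_2$. Otherwise set $g=\frac32$ and $\Theta=\frac12F_1+F_2$. In both cases $\Theta\equiv gF$, and both components of $\Theta$ have coefficient at least 1. Put $c=g/\tau<2/7$.

We claim that $(F,cD+(1-c)\mathcal N)$ is not klt. Suppose it is klt. Write $-K_Y\sim_{\mathbb Q}H+G$ with $H$ ample and $G\ge0$. For $M\in\mathcal M_Y$ general and $\eta>0$ small, put
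$$\Delta=\Theta+c\beta B+(1-c-\eta)M+\eta G.$$
Then $-(K_Y+\Delta)\equiv\eta H$ is ample. The non-klt locus of $(Y,\Delta)$ is vertical and contains two distinct fibres. This contradicts the connectedness theorem and proves the claim.

Since $c\beta<1$, there is a divisorial valuation $v$ centred at a point $p\in F$ such that
$$A(v)-\mu\le c\,(v(D)-\mu),\qquad\mu:=v(\mathcal N).\tag{4.4}$$
Normalize it by $v(\mathfrak m_p)=1$. By (4.1) and Lemma 2.2, $A(v)-\mu\ge1$. In particular, $p\in B_F$.

**Step 3. We have $\beta>1$.**

Suppose $\beta\le1$. For small $\eta>0$, the multiplier ideal $\mathcal J=\mathcal J((1-\eta)D)$ has finite cosupport. Nadel vanishing gives $H^1(F,\mathcal J)=0$, so $\mathcal O_F/\mathcal J$ has length at most one. Hence $\mathfrak m_p\subset\mathcal J_p$.

Letting $\eta\to0$, we obtain $v(D)\le A(v)+1$. Then $v(D)-\mu\le2(A(v)-\mu)$, which contradicts (4.4).

Only three cases remain:

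- $F=\mathbb P^1\times\mathbb P^1$, the curve $B_F$ has type $(1,1)$, and $\beta=2$;
- $F=\mathbb P^2$, the curve $B_F$ is a reduced conic, and $\beta=\frac32$;
- $F=\mathbb P^2$, the curve $B_F$ is a line, and $\beta=3$.

**Step 4. We may take $v$ monomial.**

Choose local coordinates at $p$ such that $B_F=\{x^\epsilon y=0\}$ with $\epsilon\in\{0,1\}$, and $v(x)=1\le v(y)=\lambda$. Write $\lambda=j/i$ in lowest terms. Let $v_0$ be the monomial valuation with these weights, and let $E_0$ be the exceptional curve of the corresponding weighted blow-up.

Suppose $v\ne v_0$. Since $v(y^i/x^j)=0$, the centre of $v$ is a point $\xi\in E_0$ off the strict transforms of both axes. The surface and $E_0$ are smooth at $\xi$.

If the strict transform of a curve $\{h=0\}$ meets $E_0$ at $\xi$ with multiplicity $k$, then the $k$-th power of a binomial $y^i-\xi x^j$ divides the leading form of $h$. Therefore
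$$k\lambda\le v_0(h)\le\lambda\operatorname{mult}_ph.$$
So the strict transform of $(1-c)\mathcal N$ meets $E_0$ at $\xi$ with multiplicity less than 1. By inversion of adjunction, its sum with $E_0$ is plt at $\xi$.

Since $v$ is a non-klt place, $E_0$ must have coefficient at least 1 in the crepant pull-back of $cD+(1-c)\mathcal N$. So (4.4) holds for $v_0$, and we replace $v$ by $v_0$.

Now $A(v)=1+\lambda$ and $v(D)=\beta(\lambda+\epsilon)$. Moreover,
$$\mu\le\lambda\operatorname{mult}_p\mathcal N\le\lambda,\qquad \mu\le(\mathcal N\cdot\{y=0\})_p,\qquad \delta\le K_F^2-\frac{\mu^2}\lambda.\tag{4.5}$$
The last inequality follows from (4.2), by computing $(N_1\cdot N_2)_p$ on the weighted blow-up. Inequality (4.4) becomes
$$\frac1c\le\frac{\beta\epsilon+(\beta-1)\mu+\beta(\lambda-\mu)}{1+(\lambda-\mu)}.\tag{4.6}$$
Since $1/c>7/2>\beta$ and $\lambda\ge\mu$, it follows that
$$\frac72<\frac1c\le\beta\epsilon+(\beta-1)\mu.\tag{4.7}$$
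In particular, $\mu>0$.

On $\mathbb P^1\times\mathbb P^1$, (4.5) gives $\mu\le4$ if $\epsilon=0$ and $\mu\le2$ if $\epsilon=1$. So $1/c\le4$ and $\tau\le8$. Since $\delta<8$, we get $V<64$, a contradiction.

For a plane conic, (4.5) gives $\mu\le6$ if $\epsilon=0$ and $\mu\le3$ if $\epsilon=1$. The right side of (4.7) is then at most 3, which is again a contradiction.

**Step 5. The case of a line.**

Now $\beta=3$, $\epsilon=0$ and $\frac74<\mu\le3$. Put $\theta=\mu/\lambda\in(0,1]$. By (4.3), (4.5) and (4.6),
$$V\le g\,\frac{\mu(9-\mu\theta)(3-\theta)}{\theta+\mu(1-\theta)}\le 9g\,\frac{(3-\theta)^2}{3-2\theta}.\tag{4.8}$$
The second inequality follows from
$$9(3-\theta)\big(\theta+\mu(1-\theta)\big)-\mu(9-\mu\theta)(3-2\theta)=\theta(3-\mu)\big(9-3\theta-\mu(3-2\theta)\big)\ge0.$$

The right side of (4.8) increases with $\theta$. It is at most 54 if $g=\frac32$. It is at most $507/8<64$ if $g=2$ and $\theta\le\frac56$. So all fibres of $Y\to\mathbb P^1$ are reduced, and $\theta>\frac56$.

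Let $\Gamma$ be the horizontal base curve through $p$. By (4.1) and (4.5),
$$0\le a(E_\Gamma,X)<\tfrac16.\tag{4.9}$$

All fibres are integral, and $B$ generates the Picard group of the generic fibre. So $B$ and $F$ generate $\operatorname{Cl}(Y)$, and $\bar F$ generates $\operatorname{Cl}(T)$. Thus $\tau$ is the integer $q$ in (C). By (4.3) and (4.7), $8\le q\le12$. Now (C) gives
$$\sum_i\Big(r_i-\frac1{r_i}\Big)\le24-\frac{41}{144}\cdot64<6.$$
So every point of $X$ has index at most 6. Every positive discrepancy over $X$ is therefore at least $\frac16$. By (4.9), $E_\Gamma$ is a divisor on $X$.

Since $p\in B_F$ and $F$ is general, $\Gamma\subset B$. For general $M\in\mathcal M_Y$, the coefficient of $\Gamma$ in the cycle $M\cdot B$ is at least $\mu>\frac32$. As $M\cdot B\cdot F=3$, we get $\Gamma\cdot F=1$.

Extract $E_\Gamma$ by a $\mathbb Q$-factorial modification $Y_1\to Y$ [BCHM, Corollary 1.4.3]. Then $Y_1$ is a contraction of $X$. Its general fibre over $\mathbb P^1$ is $\mathbb F_1$, on which the strict transform $B_1$ of $B$ cuts a ruling. A $B_1$-MMP over $\mathbb P^1$ therefore ends with a contraction of $X$ on which $B_1$ defines, relatively over $\mathbb P^1$, a fibration over a surface. ∎

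## 5. Threefolds contracting onto $P_n$

Throughout this section, $P=P_n$ is a contraction of a model $X$, and $V=V(X)$. "Essential" means essential over $P$. By Lemma 2.1(2), the essential divisors determine $\bar X$.

By Lemma 2.1(1), the centre of an essential divisor lies in the base locus of $\mathcal M_P$, while the centre of a crepant divisor does not. Hence
$$p_w\notin\operatorname{Bs}\mathcal M_P,\qquad\text{and}\qquad p_z\notin\operatorname{Bs}\mathcal M_P\ \text{ if } n=4.\tag{5.1}$$

We will degenerate $R_m(X)$ by taking its limit in the Grassmannian under a one-parameter subgroup of the torus. The limit has the same dimension. If $R_m(X)$ vanishes to order $m$ along a curve, its limit vanishes to order at least $m$ at every limit point of that curve in the smooth locus.

Volumes of polytopes are normalized so that the unit simplex has volume 1.

**Lemma 5.1.** *If the centre of an essential divisor is not contained in $\Lambda$, then $V\le64$.*

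*Proof.* In the affine coordinates $x_1,z,w$, the space $R_m(P)$ is spanned by the monomials with exponents in $m\Delta$. Here $\Delta$ is the simplex with intercepts $2n+4$, $(2n+4)/n$ and $2$. Two of these intercepts are at least 3.

**The centre is a point.** The group $\operatorname{Aut}P$ moves any point of $P\setminus\Lambda$ to the origin of this chart, so assume the centre is the origin. Let $I$ be the ideal generated by $R_m(X)$. The essential divisor $E$ satisfies
$$\operatorname{ord}_E(\mathfrak m^mI)\ge m\,(1+a(E,P)).$$
So $\operatorname{lct}_0(\mathfrak m^mI)\le1/m$.

By semicontinuity, the same inequality holds after degenerating $R_m(X)$ to a space spanned by monomials. The threshold of a monomial ideal is computed by a monomial valuation. So, after reordering the coordinates, there are weights $0\le\omega_1\le\omega_2\le\omega_3$, not all zero, such that each exponent $m\mathbf u$ in the limit satisfies
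$$\omega_1+\textstyle\sum_i\omega_iu_i\ge\omega_1+\omega_2+\omega_3.$$
Put $t=\omega_2/(\omega_2+\omega_3)\in[0,\frac12]$. Then no such $\mathbf u$ lies in
$$\Delta_t=\Delta\cap\{t(u_1+u_2)+(1-t)u_3<1\}.$$

We claim that $\operatorname{vol}\Delta_t\ge8$. By the symmetry in $u_1,u_2$, assume that the second intercept of $\Delta$ is at least 3.

- If $t\ge\frac13$, the closure of $\Delta_t$ contains the simplex with intercepts $2$, $1/t$ and $1/(1-t)$. Its volume is $2/(t(1-t))\ge8$.
- If $t\le\frac13$, the closure contains $0$, $(2,0,0)$, $(0,3,0)$, $(0,0,1)$, $(1,0,1)$ and $(0,1,1)$. Its volume is at least $3\int_0^1(2-h)(3-2h)\,dh=\frac{19}2$.

The number $t$ may depend on $m$, but the $O(m^2)$ error in counting lattice points is uniform over convex subsets of $\Delta$. Hence $V\le72-8=64$.

**The centre is a curve $C$.** By Lemmas 2.1 and 2.2, the blow-up of the generic point of $C$ gives an essential divisor. So $R_m(X)$ vanishes to order at least $m$ along $C$.

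Suppose first that $x_0/x_1$ is nonconstant on $C$. Scaling $z$ and $w$ to zero, we degenerate to sections vanishing to order $m$ along $\{z=w=0\}$. This removes the region $\{u_z+u_w<1\}$ from $\Delta$. Its volume is
$$(2n+4)+(n+4)+(n+2)\ge14,$$
so $V<64$. For $n=1$ we can always choose coordinates so that this case applies, because $p_w\notin C$.

It remains to treat $n\in\{3,4\}$ and, after a change of coordinates, $C=\{x_1=h(x_0,z,w)=0\}$. Put $k=\deg h$. By (5.1), $5\mid k$ if $n=3$, and $12\mid k$ if $n=4$.

Write a section as $s=\sum_i x_1^is_i(x_0,z,w)$. Vanishing to order $m$ along $C$ implies that $h^{m-i}$ divides $s_i$ for $i<m$. Counting dimensions gives
$$V\le\frac{(2n+3)^3+3\int_0^1\big(2n+4-t-k(1-t)\big)_+^2\,dt}{n(n+2)}.$$
This is at most $880/15$ for $n=3$ and at most $1452/24$ for $n=4$. Both numbers are less than 64. ∎

**Proposition 5.2.** *Suppose $V>64$.*

1. *If $n=1$, then $\bar X\cong P_1$.*
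2. *If $n=4$, then $\bar X\cong P_4$ or $X_{70}$.*
3. *If $n=3$, then $\bar X\cong P_3$, $X_{133/2}$ or $X_{66}$.*

*Proof.* By Lemma 5.1 and (5.1), every essential centre is a point of $\Lambda\setminus\{p_w\}$.

**(1)** An automorphism of $P_1$ moves any such point off $\Lambda$. By Lemma 5.1, there is no essential divisor.

**(2)** Suppose there is an essential centre. By (5.1), we may take it to be $p=(0:0:1:1)$. Let $\mu$ be the order at $p$ of $\mathcal M_P|_\Lambda$. Since $-K_P\cdot\Lambda=1$, we have $\mu\le1$.

Near $p$, the blow-up $\tilde P\to P$ of $\Lambda$ is a crepant resolution. Let $G$ be its exceptional divisor, and let $f\subset G$ be the fibre over $p$. Near $f$, the transform $\tilde{\mathcal M}$ restricts to $\mu f$ on $G$. So its multiplicity at each point of $f$ is at most $\mu\le1$.

By Lemma 2.2, every essential divisor over $p$ has centre $f$ on $\tilde P$, and $\operatorname{mult}_f\tilde{\mathcal M}=\mu=1$. Thus $p$ is the only base point on $\Lambda$. Moreover, the exceptional divisor of the blow-up $\hat P\to\tilde P$ of $f$ is essential. It is the divisor $Q_1$ of §2.3. If it is the only essential divisor, then $\bar X\cong X_{70}$.

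Suppose there is another. Its centre on $\hat P$ is a curve $f'\subset Q_1$ dominating $f$, and the transform $\hat{\mathcal M}$ has multiplicity at least 1 along $f'$. The system $\hat{\mathcal M}$ has degree 1 on the fibres of $Q_1\to f$. It has no base point on the strict transform of $G$ near $Q_1$. So $f'$ is a section disjoint from that transform.

In the coordinates $(x_0:x_1:u)$ on the quadric cone, such a section has equation $u=\psi(x_0,x_1)$ with $\psi$ a quadratic form. An automorphism $w\mapsto w\pm\frac12z\psi$ of $P$ reduces us to $\psi=0$. The blow-up of $f'$ then gives an essential divisor $Q_2$ of discrepancy 2. It is monomial, with weights $(\frac12,\frac12,2)$ in $(x_0,x_1,u)$.

The space $R_m(P)$ has a basis of elements
$$x_0^ax_1^{l-a}u^kz^iw^j,\qquad j\in\{0,1\},\qquad l+12k+4i+6j=12m.$$
Here $(i,j)$ is determined by $(k,l)$, and $z^iw^j$ is a unit at $p$. So these elements have linearly independent leading terms along $Q_2$, of order $l/2+2k$. The number of them with order less than $2m$ is
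$$\sum_{k=0}^{m-1}\ \sum_{\substack{0\le l<4(m-k)\\ l\text{ even}}}(l+1)=\sum_{k=0}^{m-1}4(m-k)^2=\frac{8m^3}{6}+O(m^2).$$
Hence $V\le72-8=64$, a contradiction.

**(3)** The curve $\Lambda$ is not a base curve, and $-K_P\cdot\Lambda=\frac23$. By Lemma 2.2, no smooth point of $P$ on $\Lambda$ is an essential centre. So every essential divisor has centre $p_z$.

We use $W_2\to W_1\to P$ from §2.3, and let $\mathcal M_i$ be the strict transform of $\mathcal M_P$ on $W_i$. Put
$$d_1=3\operatorname{ord}_{E_1}\mathcal M_P,\qquad d_2=2\operatorname{ord}_{E_2}\mathcal M_1.$$
Then $\mathcal M_1$ has weighted degree $d_1$ on $E_1\cong\mathbb P(1,1,2)$, and $\mathcal M_2$ has degree $d_2$ on $E_2\cong\mathbb P^2$. We have
$$a(E_1,X)=\frac{1-d_1}3,\qquad a(E_2,X)=\frac{1-d_2}2+\frac{1-d_1}6.$$

The number $d_2$ is the multiplicity of $\mathcal M_1$ on the index-one cover of the $\frac12(1,1,1)$ point. Restricting to $E_1$ shows that $d_2\le d_1\le1$. The multiplicity of $\mathcal M_2$ is at most $d_2$ at points of $E_2$, and at most $d_1$ at points of $E_1\setminus E_2$.

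If $E_2$ is essential, then so is $E_1$. So if there are no essential divisors other than these two, $\bar X$ is $P_3$, $X_{133/2}$ or $X_{66}$.

Suppose $E$ is another essential divisor. Since $a(E_i,X)\ge0$, we have $a(E,W_2,\mathcal M_2)\le0$. The threefold $W_2$ is smooth along $E_1\cup E_2$. By Lemma 2.2, the centre of $E$ is a curve $C\subset E_1\cup E_2$ with $\operatorname{mult}_C\mathcal M_2=1$.

The degree bounds show that $C$ is a line in $E_2$ or the strict transform of a ruling of $E_1$. In both cases $C$ meets $E_2$, so $d_1=d_2=1$. Hence $W_2$ is a contraction of $X$, and $R_m(X)\subset R_m(W_2)$ vanishes to order at least $m$ along $C$.

Use the orders $(a,e_1,e_2)$ along $\{x_0=0\}$, $E_1$ and $E_2$ as lattice coordinates. The corresponding monomial is
$$x_0^a\,x_1^{1+2e_2-e_1-a}\,z^{3-3e_1+e_2}\,w^{2e_1-e_2}.$$
So the anticanonical polytope of $W_2$, which has volume 66, is
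$$0\le e_2\le2e_1,\qquad 3e_1-e_2\le3,\qquad 0\le a\le1+2e_2-e_1.$$

If $C$ is a ruling, we may assume that $C=E_1\cap\{x_0=0\}$. Vanishing along $C$ removes the region $a+e_1<1$. This is the simplex with vertices $(0,0,0)$, $(1,0,0)$, $(0,1,0)$ and $(0,1,2)$, of volume 2.

Suppose instead that $C$ is a line in $E_2$, whose coordinates are $(x_0:x_1:w^2)$. The strict transform of $\Lambda$ has degree zero and is not a base curve, so it is disjoint from the base locus. Thus $C$ avoids $(0:0:1)$, and scaling $w$ degenerates $C$ to $E_1\cap E_2$. Vanishing along that line removes the region $e_1+e_2<1$.

This region lies over the triangle with vertices $(0,0)$, $(1,0)$ and $(\frac13,\frac23)$ in the $(e_1,e_2)$-plane. Its heights at those vertices are $1$, $0$ and $2$. So its volume is $\frac23(1+0+2)=2$.

In both cases $V\le66-2=64$, a contradiction. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.1.** The six threefolds have the stated properties by §2.3. Conversely, write a canonical Fano threefold of degree greater than 64 as $\bar X$ for a model $X$. Let $X^*$ be a primitive model that is a contraction of $X$. Then $V(X^*)\ge V(X)>64$.

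By Propositions 4.1 and 3.1, one of $P_1,P_3,P_4$ is a contraction of $X^*$, and hence of $X$. Proposition 5.2 now gives the list. ∎

**Proof of Corollary 1.2.** The anticanonical model of $X$ is a canonical Fano threefold of the same degree. It is not Gorenstein, since $K_X$ is the pull-back of its canonical divisor. Apply Theorem 1.1. ∎

**Proof of Theorem 1.3.** Let $X$ be a model with $\bar X$ terminal and $V(X)\ge64$. No $P_n$ is a contraction of $X$. Indeed, the crepant divisor over $p_w$ would lie on $X$, and by (5.1) it would be contracted by $X\to\bar X$.

By Proposition 3.1, no $\mathbb Q$-factorial contraction of $X$ has a fibration over a surface. Applying Proposition 4.1 to a primitive contraction of $X$, we find that $\mathbb P^3$ is a contraction of $X$.

An essential divisor over $\mathbb P^3$ would force every section in $R_m(X)$ to vanish at a fixed point to order at least $\eta m$, for some $\eta>0$ independent of $m$. This would give $V(X)<64$. So there is no essential divisor, and $\bar X\cong\mathbb P^3$. ∎
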